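# The optimal bound for MBM classes on hyperkähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a simple hyperkähler manifold of dimension $2n$ with $b_2\geq 5$. By a theorem of Amerik and Verbitsky, its Kähler cone is a chamber of the arrangement of hyperplanes orthogonal to the MBM classes. We prove that every MBM class $z$, scaled so that its values on integral isotropic vectors generate $\mathbb Z$, satisfies $q(z,z)\geq -\frac{(n+3)^2}{8r}$, where $r$ is a constant determined by $c_2(M)$. For all known deformation types, this scaling means that $z$ is a primitive homology class. The inequality extends the Hassett–Tschinkel bound $-\frac{n+3}{2}$ from Hilbert schemes of K3 surfaces to arbitrary deformation types, and it is sharp in every dimension. Equality forces a deformation of $M$ to contain a Lagrangian $\mathbb P^n$, and it determines the Riemann–Roch polynomial.

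**Contents**

1. Introduction
2. LLV algebra, harmonic polynomials and the Todd class
3. Contraction loci of MBM classes
4. Volume of a contraction locus
5. MBM classes and the Kähler cone

## 1. Introduction

### 1.1. Squares of MBM classes: an introduction

The walls of the Kähler cone of a K3 surface are orthogonal to classes of square $-2$. Amerik and Verbitsky [AV1] found the replacement for these classes in higher dimension, the MBM classes. They proved that MBM classes are deformation invariant and cut out the Kähler cone, and conjectured that the primitive ones have bounded square [AV1, Conjecture 6.4]. They later proved the conjecture for $b_2\geq5$ by homogeneous dynamics [AV2, AV3]. That method gives no value for the bound.

Hassett and Tschinkel [HT] proposed that the most negative extremal curves are the lines in Lagrangian projective spaces. For manifolds of $K3^{[n]}$ type such a line has square $-\frac{n+3}{2}$, and this bound was established in [BM, BHT, Mo]. The walls for the other known types were found in [Y, MR, MO]. These results all use moduli spaces of sheaves on surfaces.

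In this paper we prove a sharp bound without using a model for $M$. We contract the MBM class and estimate the volume of the image of the exceptional locus in three ways. Two upper bounds come from the Hodge–Riemann relations, and a lower bound comes from restricting to a Lagrangian torus. Eliminating the volume and the Fujiki constant gives the result.

The upper bounds build on Jiang's use of the Hodge–Riemann relations for $\sqrt{\operatorname{td}}$ [J], and on the symmetry of this class found by Markman [Ma] and Beckmann [Be]. A relation between $\sqrt{\operatorname{td}}$ and the class of a Lagrangian plane was conjectured by Song; see [Ob].

### 1.2. Hyperkähler manifolds and their numerical invariants

Throughout, $M$ is a simple hyperkähler manifold of complex dimension $2n$, and $q$ is its Beauville–Bogomolov–Fujiki form. We write $q(x)=q(x,x)$ and identify $H_2(M,\mathbb Q)$ with $H^2(M,\mathbb Q)$ by means of $q$. A deformation of $M$ is a complex structure in the same component of the Teichmüller space.

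**Theorem 1.1:** ([HS], [NW]) There are positive rational numbers $c$ and $r$ such that, for all $x\in H^2(M,\mathbb R)$,
$$\int_M e^x\sqrt{\operatorname{td}}=\frac{c}{n!}\left(\frac{q(x)}2+r\right)^n.\qquad\blacksquare$$

**Remark 1.2:** Thus $c$ is the reduced Fujiki constant, and $r$ is determined by the numbers $\int_M c_2\,x^{2n-2}$. For the $K3^{[n]}$ type, $c=1$ and $r=\frac{n+3}{4}$.

**Definition 1.3:** A rational $(1,1)$-class $z$ with $q(z)<0$ is **MBM** if some monodromy image of $z$ has type $(1,1)$ and is orthogonal to a codimension one face of the Kähler cone of a birational hyperkähler model.

**Theorem 1.4:** ([AV1, Corollary 5.13, Theorem 6.2]) An MBM class remains MBM on every deformation where it has type $(1,1)$. The Kähler cone is one of the chambers into which the hyperplanes $z^\perp$, for $z$ an MBM class of type $(1,1)$, divide the positive cone. $\blacksquare$

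### 1.3. Main results

From now on $b_2(M)\geq5$. By Meyer's theorem, the isotropic vectors of $H^2(M,\mathbb Z)$ span a sublattice of finite index.

**Definition 1.5:** A class $z\in H^2(M,\mathbb Q)$ is **normalized** if the numbers $q(z,\ell)$, for isotropic $\ell\in H^2(M,\mathbb Z)$, generate the group $\mathbb Z$.

**Remark 1.6:** Every rational ray contains exactly one normalized class. If $H^2(M,\mathbb Z)$ is spanned by isotropic vectors, the normalized classes are the primitive elements of $H_2(M,\mathbb Z)$ modulo torsion. This holds whenever the lattice is even and contains a hyperbolic plane, in particular for all known deformation types.

**Theorem 1.7:** Let $M$ be a simple hyperkähler manifold of dimension $2n$ with $b_2\geq5$, and $z$ a normalized MBM class. Then
$$q(z,z)\ \geq\ -\frac{(n+3)^2}{8r}.$$
If equality holds, then, up to sign and monodromy, $z$ is the class of a line in a Lagrangian $\mathbb P^n$ on a deformation of $M$. In that case every line bundle $L$ on every deformation of $M$ satisfies
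$$\chi(L)=\binom{\frac{n+3}{8r}\,q(L)+n+1}{n}.$$

**Proof:** See Subsection 5.2. $\blacksquare$

**Remark 1.8:** The bound is attained for every $n$. If $C$ is a smooth rational curve on a K3 surface, a line in $C^{[n]}\cong\mathbb P^n$ gives a primitive MBM class of square $-\frac{n+3}{2}$ on the Hilbert scheme [HT].

Theorem 1.7 comes from a statement about actual curves. This statement also gives a bound that is linear in the codimension of the locus the curves cover.

**Theorem 1.9:** In the situation of Theorem 1.7, replace $z$ by a suitable monodromy image. Then some projective deformation of $M$ contains a subvariety of codimension $k\geq1$ whose general point lies on a smooth $\mathbb P^k$ contained in it. The lines in these spaces have class $R=\pm dz$ for a positive integer $d$, and
$$-q(R,R)\ \leq\ d\cdot\min\left\{\frac{(n+3)^2}{8r},\ \ \frac34\,(k+2)\,c^{1/n}\right\}.$$

**Proof:** See Subsection 5.2. $\blacksquare$

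We obtain a numerical complement to Theorem 1.4. For $n=1$ it is the classical criterion involving $(-2)$-classes.

**Corollary 1.10:** Let $\omega$ be a Kähler class on $M$, and $a$ a class in the positive cone. Suppose that $q(a,z)>0$ for every normalized $(1,1)$-class $z$ with $q(\omega,z)>0$ and $-\frac{(n+3)^2}{8r}\leq q(z)<0$. Then $a$ is Kähler.

**Proof:** See Subsection 5.2. $\blacksquare$

**Remark 1.11:** One would like to have Theorem 1.9 without the factor $d$. We have not proved this. One has $d=1$ when $R$ is primitive and $H^2(M,\mathbb Z)$ is spanned by isotropic vectors. We also do not treat $b_2=4$.

Two inputs of the proof come from recent preprints. They are stated as Theorem 3.4 (symplectic singularities are conical) and Theorem 4.5 (the SYZ conjecture, with a description of the base).

## 2. LLV algebra, harmonic polynomials and the Todd class

This section sets up the linear algebra behind the upper bounds.

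### 2.1. LLV algebra and the Mukai pairing

Let $\widetilde H=\mathbb R\alpha\oplus H^2(M,\mathbb R)\oplus\mathbb R\beta$. We give it the form $(\cdot,\cdot)$ which equals $-q$ on $H^2$, and for which $\alpha,\beta$ are isotropic, orthogonal to $H^2$, and satisfy $(\alpha,\beta)=1$. Its signature is $(b_2-2,4)$. A **unit vector** is a vector of square $+1$.

For $x\in H^2$, define $L_x\in\mathfrak{so}(\widetilde H)$ by $\alpha\mapsto x$, $x'\mapsto q(x,x')\beta$, $\beta\mapsto0$. Put
$$\alpha_x:=e^{L_x}\alpha=\alpha+x+\tfrac12q(x)\beta .$$
The **Mukai pairing** on $H^{ev}:=H^{ev}(M,\mathbb R)$ is $\langle a,b\rangle=\int_Ma^\vee b$, where $a^\vee=(-1)^ia$ for $a\in H^{2i}$.

**Theorem 2.1:** (Looijenga–Lunts [LL], Verbitsky [V]; see [T] for this formulation) The Lie algebra $\mathfrak{so}(\widetilde H)$ acts on $H^{ev}$ and preserves the Mukai pairing. Moreover:

1. $L_x$ acts as multiplication by $x$. If $q(x)\neq0$, it belongs to a Lefschetz $\mathfrak{sl}_2$-triple in $\mathfrak{so}(\widetilde H)$.
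2. If $\Omega$ is the symplectic form of a deformation of $M$, the infinitesimal rotation of the plane spanned by $\operatorname{Re}\Omega,\operatorname{Im}\Omega$ acts on $H^{i,j}$ as a fixed non-zero multiple of $i-j$. $\blacksquare$

**Proposition 2.2:** Let $\Pi\subset\widetilde H$ be a negative definite 4-dimensional subspace. Then the Mukai pairing is positive definite on the $\mathfrak{so}(\Pi)$-invariants in $H^{ev}$.

**Proof:** All such subspaces are conjugate under the connected group. We may therefore assume that $\Pi$ is spanned by $\operatorname{Re}\Omega$, $\operatorname{Im}\Omega$, a Kähler class $\omega$, and $\alpha-\beta$.

An invariant class $v$ is a sum of $(j,j)$-classes. It is also killed by the rotation of the plane spanned by $\omega$ and $\alpha-\beta$. This rotation is proportional to $L_\omega-\lambda\Lambda_\omega$, and $\lambda>0$ because its eigenvalues are imaginary.

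Write $v=\sum\omega^i\xi_{j,i}$, where $\xi_{j,i}\in H^{j,j}$ is primitive and $0\leq i\leq 2n-2j$. The equation $L_\omega v=\lambda\Lambda_\omega v$ reads
$$\xi_{j,i-1}=\lambda(i+1)(2n-2j-i)\,\xi_{j,i+1},\qquad \xi_{j,-1}=0 .$$
Hence $\xi_{j,i}=0$ for odd $i$, and $\xi_{j,i}$ is a positive multiple of $\xi_{j,0}$ for even $i$. So $\langle v,v\rangle$ is a combination, with positive coefficients, of the numbers $(-1)^j\int_M\xi_{j,0}^2\,\omega^{2n-2j}$. The Hodge–Riemann relations finish the proof. $\blacksquare$

### 2.2. Harmonic polynomials

Let $V$ be a non-degenerate real quadratic space of dimension $N\geq5$. We equip $S^lV$ with the form given by $(x^l,y^l)=(x,y)^l$, and view $a\in S^lV$ as the polynomial $a(y)=(a,y^l)$.

The harmonic polynomials form an absolutely irreducible $\mathfrak{so}(V)$-module $\mathcal H_l(V)$. It contains $y^l$ for isotropic $y$, and its orthogonal complement consists of the multiples of the quadratic form. Let $\operatorname{pr}$ be the orthogonal projection onto $\mathcal H_l(V)$, and put
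$$h_l(N):=\prod_{j=0}^{l-1}\frac{N-2+j}{N-2+2j}.$$

**Claim 2.3:** Let $\varepsilon\in V$ be a unit vector and $W=\varepsilon^\perp$. For $m\leq l$, define $\kappa_l:\mathcal H_m(W)\to\mathcal H_l(V)$ by $\kappa_l(f)=\operatorname{pr}(f\varepsilon^{l-m})$.

1. Every $\mathfrak{so}(W)$-map $\mathcal H_m(W)\to\mathcal H_l(V)$ is a multiple of $\kappa_l$. For $m>l$, every such map is zero.
2. For unit vectors $y$ one has $\kappa_l(f)(y)=f(y)\,G_l((\varepsilon,y))$. Here $G_l$ is a polynomial depending only on $l,m,N$, and $G_l(1)=h_{l-m}(N+2m)$.
3. The map $\kappa_l$ multiplies the bilinear form by $\|\kappa_l\|^2:=\binom lm^{-1}h_{l-m}(N+2m)$.

**Proof:** The first statement is the classical branching rule.

Put $t=(\varepsilon,y)$ and $s=(y,y)-t^2$. The Laplacian of $fs^at^b$ is
$$f\cdot\big(2a(2a+2m+N-3)\,s^{a-1}t^b+b(b-1)\,s^at^{b-2}\big).$$
Therefore $\kappa_l(f)=f\cdot\widetilde G(s,t)$, where $\widetilde G$ depends only on $l-m$ and $N+2m$. Comparing with the case $m=0$, we see that $G_l(t)=\widetilde G(1-t^2,t)$ is the monic Gegenbauer polynomial of degree $l-m$ with parameter $\frac12(N+2m-2)$. Its value at $1$ is $h_{l-m}(N+2m)$.

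This value is also the coefficient of $t^{l-m}$ in $\widetilde G$. Terms of different degree in $t$ are orthogonal, so
$$(\kappa_lf,\kappa_lf')=(f\widetilde G,f't^{l-m})=G_l(1)\,(ft^{l-m},f't^{l-m})=G_l(1)\tbinom lm^{-1}(f,f').\qquad\blacksquare$$

Now let $V$ be either $\widetilde H$ or the orthogonal complement of a unit vector in $\widetilde H$. For $\mathfrak{so}(V)$-maps $\iota,\iota':\mathcal H_l(V)\to H^{ev}$, Schur's lemma defines a real number $[\iota,\iota']$ by
$$\langle\iota a,\iota'b\rangle=[\iota,\iota']\,(a,b).$$
We write $\|\iota\|^2=[\iota,\iota]$.

**Corollary 2.4:** The form $[\cdot,\cdot]$ is positive definite.

**Proof:** Choose a negative definite 4-dimensional subspace $\Pi\subset V$ and a unit vector $y\in V$ orthogonal to it. The element $\operatorname{pr}(y^l)$ is $\mathfrak{so}(\Pi)$-invariant, and it has positive square by Claim 2.3 with $m=0$. Apply Proposition 2.2 to its image. $\blacksquare$

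### 2.3. The square root of the Todd class

From now on $N=b_2+2$. The class $1\in H^0$ is a lowest weight vector. It defines an $\mathfrak{so}(\widetilde H)$-map $\psi:\mathcal H_n(\widetilde H)\to H^{ev}$ with
$$\psi(\alpha_x^n)=e^x,\qquad\|\psi\|^2=\frac c{n!}.\tag{2.1}$$
The second equality is the Fujiki relation.

**Theorem 2.5:** ([Ma, Theorem 1.7], applied to $\mathcal O_M$; see also [Be]) The class $\sqrt{\operatorname{td}}$ is killed by the stabilizer in $\mathfrak{so}(\widetilde H)$ of the unit vector $y_0=(\alpha+r\beta)/\sqrt{2r}$. $\blacksquare$

The irreducible modules containing a non-zero vector with this property are the $\mathcal H_l(\widetilde H)$, and the vector is then proportional to $\operatorname{pr}(y_0^l)$. For degree reasons, only $l\leq n$ occurs in $H^{ev}$. Hence there are $\mathfrak{so}(\widetilde H)$-maps $\tau_l:\mathcal H_l(\widetilde H)\to H^{ev}$ such that the function
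$$v(y):=\sum_{l=0}^n\tau_l(\operatorname{pr}y^l)$$
satisfies $v(y_0)=\sqrt{\operatorname{td}}$. The images of different $\tau_l$ are orthogonal. By equivariance, and because $\langle\sqrt{\operatorname{td}},\sqrt{\operatorname{td}}\rangle=\chi(\mathcal O_M)$, we have
$$v\left(\frac{\alpha_x+r\beta}{\sqrt{2r}}\right)=e^x\sqrt{\operatorname{td}},\qquad\sum_l\|\tau_l\|^2\,h_l(N)=n+1.\tag{2.2}$$

## 3. Contraction loci of MBM classes

### 3.1. Contracting an MBM class

**Proposition 3.1:** Let $z$ be an MBM class. After replacing $z$ by a monodromy image, there is a projective deformation $X$ of $M$ and a birational morphism $\varphi:X\to Y$ to a normal projective variety with the following properties. The morphism is not an isomorphism, and the class of every contracted curve is proportional to $z$.

**Proof:** Choose a deformation whose rational Néron–Severi space is spanned by $z$ and a positive class. It is projective, of Picard number two. By Theorem 1.4, after applying monodromy and passing to a birational model $X$, the hyperplane $z^\perp$ supports a face of the Kähler cone.

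Take a class in the relative interior of this face, and let $A$ be its orthogonal projection to $NS(X)_{\mathbb R}$. The projection preserves degrees on curves and does not decrease the square. So $A$ is nef and big. It spans the rational line $z^\perp\cap NS(X)_{\mathbb R}$, so we may scale it to be integral. It is not ample, since it lies in $z^\perp$.

The base point free theorem now gives $\varphi$. Contracted curves are orthogonal to $A$, hence proportional to $z$. $\blacksquare$

Fix an irreducible component $S$ of $\operatorname{Sing}Y$ and a general point $y\in S$. Put $\Phi=\varphi^{-1}(y)$.

**Theorem 3.2:** ([W], [Ka], [CMSB]) The dimension of $S$ is an even number $2m$. Every irreducible component of $\Phi$ has dimension $k:=n-m$, and its normalization is $\mathbb P^k$. $\blacksquare$

We need a smooth component, together with its intersection number with the exceptional locus. For isolated singularities this question goes back to [CMSB]. It was settled in dimension four in [WW]. It is also the subject of the recent preprint [LiLi], which likewise uses torus weights and a Mukai flop. We claim no priority for the local statement, but prove the version that we use.

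**Claim 3.3:** Let $P\subset X$ be a submanifold isomorphic to $\mathbb P^k$, with $N_{P/X}\cong\Omega^1_P\oplus\mathcal O_P^{2m}$. Let $R$ be the class of a line in $P$, and $R^\perp$ its orthogonal complement in $H^2(M,\mathbb R)$.

1. The natural map $H^1(T_X)\to H^1(N_{P/X})=\mathbb C$ is identified with the restriction $H^{1,1}(X)\to H^{1,1}(P)$.
2. The class $[P]$ is killed by $\mathfrak{so}(R^\perp)$.

**Proof:** Since $P$ is isotropic, the symplectic form gives a surjection $N_{P/X}\to\Omega_P^1$. It vanishes on $\mathcal O_P^{2m}$, so it induces an isomorphism on $H^1$. This proves the first statement.

It follows that the normal bundle of $P$ in the total space of the Kuranishi family has no $H^1$. Thus $P$ moves there in a smooth family, whose map to $\operatorname{Def}(X)$ has corank one at $P$. So $P$ deforms over an open subset of the hypersurface where $R$ has type $(1,1)$. By Theorem 2.1, $[P]$ is killed by the rotations of an open set of planes in $R^\perp$. These rotations span $\mathfrak{so}(R^\perp)$. $\blacksquare$

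### 3.2. A torus action on the transversal slice

**Theorem 3.4:** (Namikawa–Odaka [NO, Theorem 1.1]) Let $Y$ be a projective symplectic variety with a projective symplectic resolution, and $y\in Y$. Then the analytic germ $(Y,y)$ is isomorphic to the germ at the vertex of an affine variety $C$, namely the metric tangent cone of the Ricci-flat metric at $y$. The cone metric is hyperkähler on the smooth locus, and its dilations grade $\mathbb C[C]$ with positive real weights. $\blacksquare$

We use two standard properties of such tangent cones.

- The metric and complex singular sets coincide, and holomorphic functions are harmonic [DS].
- A non-constant homogeneous harmonic function has weight at least $1$, and those of weight $1$ are the linear functions on the maximal Euclidean factor. This is the Lichnerowicz–Obata theorem; see [Ke] for singular cones.

**Proposition 3.5:** A neighbourhood of $\Phi$ in $X$ is isomorphic to a neighbourhood of $\Phi\times\{0\}$ in $X_0\times\mathbb C^{2m}$. Here $(X_0,\sigma)$ is a holomorphically symplectic manifold of dimension $2k$, all of whose compact curves lie in $\Phi$. The semigroup $\{t\in\mathbb C^*:|t|\leq1\}$ acts holomorphically on $X_0$, and $\sigma$ has weight $2$. The set $\Phi$ is cut out by functions of positive weight, and every point has a limit as $t\to0$.

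**Proof. Step 1: the weights are integers.** Let $\sigma$ be the parallel symplectic form on $C$. It has weight $2$. The singular locus of $C$ is smooth at the vertex, so it is a symplectic leaf there [Ka]. Choose homogeneous functions $x_1,\dots,x_{2m}$ on $C$ which give coordinates on this leaf.

The matrix of Poisson brackets $\{x_i,x_j\}$ is invertible at the vertex. So for each $i$ there is a $j$ such that the weights of $x_i$ and $x_j$ add up to $2$. Since all weights are at least $1$, every $x_i$ has weight $1$, and the brackets are constant.

The real and imaginary parts of the $x_i$ are therefore linear functions on the maximal Euclidean factor. They separate the points of $\operatorname{Sing}C$. Hence $C=\mathbb R^{4m}\times C_0$ isometrically, where $C_0$ has no Euclidean factor and is a cone over a compact manifold. As $C_0$ has no parallel vector fields, the splitting is compatible with the hyperkähler structure.

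The three Reeb fields on the link of $C_0$ integrate to an action of $SU(2)$. Each of their flows is thus $2\pi$-periodic, and all weights are integers. (Compare [NO, Theorem 6.16].)

**Step 2: lifting to $X$.** Let $\theta$ be the contraction of $\sigma$ with the Euler field. Both forms extend to the resolution [KS], and $\sigma$ stays non-degenerate because $\varphi$ is crepant. So the Euler field lifts. By properness, the semigroup acts on the preimage of a stable neighbourhood of the vertex.

Let $X_0$ be the common zero set of the $x_i$ in this preimage. It is a symplectic submanifold, and the commuting Hamiltonian flows of the $x_i$ give the product decomposition. Limits exist because $\varphi$ is proper. Compact curves are contracted by $\varphi$, so those in $X_0$ lie in $\Phi$. $\blacksquare$

### 3.3. Projective spaces in the general fibre

**Theorem 3.6:** There is an irreducible subvariety $Z\subset X$ of codimension $k$, dominating $S$, such that every component $P$ of its general fibre satisfies
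$$P\cong\mathbb P^k,\qquad N_{P/X}\cong\Omega_P^1\oplus\mathcal O_P^{2m},\qquad(-1)^k\,Z\cdot P\leq k+1 .$$

**Proof. Step 1: an attracting fixed component.** Near each fixed point of $X_0$ we use coordinates in which the action is linear. The points converging to a fixed component with a negative normal weight form a set of measure zero. So some fixed component $\Sigma\subset\Phi$ has no negative weights.

Put $j=\dim\Sigma$. The form $\sigma$ pairs the weights $w$ and $2-w$. Hence the weights along $\Sigma$ are $0,1,2$, with multiplicities $j,\ 2k-2j,\ j$.

In Steps 2–5 we find a smooth component of $\Phi$. If $j=k$, then $\Sigma$ is one, so we assume $j<k$.

**Step 2: weights on the normalization.** Let $F\supset\Sigma$ be a component of $\Phi$, with normalization $\nu:\mathbb P^k\to F$. The group $\mathbb C^*$ acts on $F$ and on $\mathbb P^k$. Let $\Lambda\subset\mathbb P^k$ be the fixed linear subspace which attracts the general point as $t\to0$.

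Every point of $\nu^{-1}(\Sigma)$ has arbitrarily small stable neighbourhoods, so it lies in $\Lambda$. Conversely, $\nu(\Lambda)$ is connected and fixed. Thus $\nu^{-1}(\Sigma)=\Lambda$, and $\nu$ restricts to a finite surjection $g:\Lambda\to\Sigma$. In particular $\dim\Lambda=j$. A smooth image of a projective space is a projective space [La], so $\Sigma\cong\mathbb P^j$.

The normal weights along $\Lambda$ are at most $2$, since a direction of greater weight would be contracted by $\nu$. The linear space spanned by $\Lambda$ and the directions of weight $2$ maps finitely to the component of the fixed locus of $t=-1$ through $\Sigma$. That component is a symplectic manifold of dimension $2j$. Since $\nu^*\sigma=0$, the linear space has dimension at most $j$.

So all normal weights equal $1$. The fixed locus in $\mathbb P^k$ consists of $\Lambda$ and a complementary subspace $\Lambda'$.

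**Step 3: $\nu$ is an embedding outside $\Lambda$.** Let $\Sigma'$ be the fixed component containing $\nu(\Lambda')$. Near $\Sigma'$, the vanishing of the coordinates of positive weight defines a connected submanifold $D$. All functions of positive weight vanish on $D$, so $D\subset\Phi$.

The weights along $\Lambda'$ are non-positive, so a neighbourhood of $\Lambda'$ maps into $D$. Thus $\dim D=k$, and this map is open. It is generically injective, hence injective, hence an open embedding.

Every point of $\mathbb P^k\setminus\Lambda$ flows to $\Lambda'$ as $t\to\infty$. Therefore $\nu:\mathbb P^k\setminus\Lambda\to F\setminus\Sigma$ is an isomorphism.

**Step 4: choosing $F$.** We claim that $g$ is an isomorphism for a suitable $F$. This is clear if $j=0$. Otherwise, take a line $\lambda\subset\Sigma$ through a general point.

A rational curve on $X$ moves in a family of dimension at least $2n-2$ ([Ra]; see [AV1, Theorem 4.1]). So $\lambda$ moves in $X_0$ in an irreducible family of dimension at least $2k-2$. This family lies in a single component $F$ of $\Phi$, and $F\supset\Sigma$ by the choice of $\lambda$.

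The lines of $\Sigma$ depend on only $2j-2$ parameters. Hence a general member of the family is not contained in $\Sigma$, and it lifts to $\mathbb P^k$ by Step 3. Let $H$ be ample on $X$, and write $g^*\mathcal O(1)=\mathcal O(\delta)$. Then
$$H\cdot\lambda\ \geq\ \deg\nu^*H\ =\ \delta\,(H\cdot\lambda).$$
So $\delta=1$, and $g$ is an isomorphism.

**Step 5: $F$ is smooth.** Take coordinates $(s,w,\xi)$ of weights $0,1,2$ near a point of $\Sigma$. At points with $w=0$ one has $\theta=\sum a_{ii'}(s)\,\xi_i\,ds_{i'}$, with $(a_{ii'})$ invertible.

By Steps 2 and 4, there are coordinates $(s,\zeta)$ of weights $0,1$ on $\mathbb P^k$ in which
$$\nu(s,\zeta)=\big(s,\ w_s(\zeta),\ \xi_s(\zeta)\big),$$
with $w_s$ linear and $\xi_s$ quadratic. Suppose $w_s(\zeta)=0$. Since $\mathbb P^k$ has no holomorphic 1-forms, $\nu^*\theta=0$, and this gives $\xi_s(\zeta)=0$. As $\nu$ is finite, $\zeta=0$.

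So $\nu$ is an immersion along $\Lambda$. Together with Steps 3 and 4, this shows that $\nu$ is an embedding.

**Step 6: the variety $Z$.** Let $Z$ be the component of the exceptional locus containing the smooth component $F$. The components of its geometric generic fibre over $S$ are Galois conjugate. As $y$ is general, all components of $Z\cap\Phi$ are smooth. Each is a Lagrangian $\mathbb P^k$ in $X_0$, which gives the normal bundle.

If $k=1$, then $Z\cdot F\geq\deg\Omega^1_F=-2$, and we are done. For $k\geq2$, we show that $F$ meets no other component $F'$ of $Z\cap\Phi$. This gives $Z\cdot F=c_k(\Omega_F^1)=(-1)^k(k+1)$.

**Step 7: $F\cap F'$ is finite.** Suppose that it contains an irreducible curve $\Gamma$. Let $i\geq1$ be maximal such that the local equations of $F$ in $X_0$, restricted to $F'$, vanish to order at least $i$ at every point of $\Gamma$. Their $i$-th derivatives give a non-zero homomorphism
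$$T_F|_\Gamma\cong N^*_{F/X_0}|_\Gamma\longrightarrow S^i\Omega^1_{F'}|_\Gamma .$$
The source is ample and the target has ample dual, which is impossible.

**Step 8: $F\cap F'$ is empty.** We flop $F$ inside the twistor family, following Huybrechts [Hu]. Let $\mathcal X$ be a neighbourhood of $\Phi$ in a twistor space of $X$. It has dimension $2n+1$ and trivial canonical bundle. We take it to contain $F\times\Delta$ as a closed submanifold, where $\Delta\subset\mathbb C^{2m}$ is a small ball.

By Claim 3.3, the normal bundle of $F\times\Delta$ restricts on each fibre to the non-split extension of $\mathcal O$ by $\Omega_F^1$. This extension is $\mathcal O(-1)^{k+1}$. Blow up $F\times\Delta$, and contract the exceptional divisor $E\cong F\times\mathbb P^k\times\Delta$ along the factor $F$. The result is a complex manifold $\mathcal X^+$ with trivial canonical bundle.

Suppose that $F\cap F'\neq\emptyset$, and take a general line in $F'$ through a point of this set. By Riemann–Roch, its strict transform moves in $\mathcal X^+$ in a family of dimension at least $2n-2$. A very general twistor fibre contains no curves, so this family stays in the central fibre. Its members are contracted in $Y$, so they lie in the strict transforms of the spaces $F'\times\{s\}$, $s\in\Delta$.

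By Step 7, the contraction of $E$ is finite on the strict transform of $F'\times\Delta$. The family therefore lifts to the blow-up, and the degrees on $H$ and on $E$ are constant in it. So its members are lines in some $F'\times\{s\}$ which meet the finite set $(F\cap F')\times\{s\}$. Such lines depend on $2m+k-1<2n-2$ parameters, a contradiction. $\blacksquare$

## 4. Volume of a contraction locus

We keep $Z$ and $P$ from Theorem 3.6, and let $R$ be the class of a line in $P$. It is proportional to $z$. Put
$$u=-q(R)>0,\qquad\rho=2ru,\qquad\varepsilon=R/\sqrt u,\qquad W=\varepsilon^\perp\subset\widetilde H,$$
and
$$p(t)=\binom{t+\frac{k-1}2}{k}.$$
Then $p(-t)=(-1)^kp(t)$. The description of $N_{P/X}$ shows that $\sqrt{\operatorname{td}}|_P=\operatorname{td}(P)\,e^{-c_1(P)/2}$. Riemann–Roch on $P$ therefore gives
$$\int_Pe^x\sqrt{\operatorname{td}}=p\big(q(R,x)\big).\tag{4.1}$$

### 4.1. Upper bounds from the Hodge–Riemann relations

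**Proposition 4.1:** There is an $\mathfrak{so}(W)$-map $\iota:\mathcal H_m(W)\to H^{ev}$ and a number $c_S>0$ such that
$$\iota(\alpha^m)=[Z],\qquad\iota(\beta^m)=\frac{c_S}{m!}[P],\qquad\|\iota\|^2\leq\frac{(k+1)\,c_S}{m!}.$$

**Proof:** The class $[P]$ has degree $2n+2m$. It is killed by $L_x$ for $x\in R^\perp$, since such $x$ restrict to zero on $P$. It is killed by $\mathfrak{so}(R^\perp)$ by Claim 3.3. So it is a highest weight vector for $\mathfrak{so}(W)$, of the same weight as $\beta^m$. Let $\iota_0$ be the $\mathfrak{so}(W)$-map with $\iota_0(\beta^m)=[P]$.

Let $A\in R^\perp$ be the pullback of an ample class on $Y$. Both $A^{2m}\iota_0(\alpha^m)$ and $A^{2m}[Z]$ are positive multiples of $[P]$. By hard Lefschetz for $A$ (Theorem 2.1), $[Z]$ is a positive multiple of $\iota_0(\alpha^m)$. Rescaling $\iota_0$ gives $\iota$ and defines $c_S$. Finally,
$$\|\iota\|^2=\langle\iota\alpha^m,\iota\beta^m\rangle=\frac{c_S}{m!}(-1)^k\,Z\cdot P.\qquad\blacksquare$$

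The number $c_S$ plays the role of a Fujiki constant for $S$, counted with the number of components of a general fibre of $Z$.

Let $\tau:\mathcal H_l(\widetilde H)\to H^{ev}$ be an $\mathfrak{so}(\widetilde H)$-map. By Claim 2.3, the images of $\iota$ and $\tau$ are orthogonal if $l<m$. If $l\geq m$, there is a number $\gamma(\tau)$ with
$$\langle\iota f,\tau a\rangle=\gamma(\tau)\,(\kappa_lf,a),\qquad\text{hence}\qquad[\iota,\tau\kappa_l]=\gamma(\tau)\,\|\kappa_l\|^2.\tag{4.2}$$

**Proposition 4.2:** For all $x\in H^2(M,\mathbb R)$,
$$\int_Ze^x=c_S\,\frac{q(R,x)^k}{k!}\,\frac{(q(x)/2)^m}{m!}.\tag{4.3}$$
Moreover,
$$c_S\,u^k\,h_k(N+2m)\leq(k+1)!\;c.\tag{4.4}$$

**Proof:** Apply (4.2) with $\tau=\psi$ and $a=\alpha_x^n$. This gives
$$\langle\iota f,e^x\rangle=\gamma(\psi)\,f(\alpha_x)\,\big(-q(R,x)/\sqrt u\big)^k .$$
For $f=\beta^m$, the left side is $\frac{c_S}{m!\,k!}(-q(R,x))^k$, and $f(\alpha_x)=1$. So $\gamma(\psi)=\frac{c_Su^{k/2}}{m!\,k!}$. Taking $f=\alpha^m$ now gives (4.3).

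By Corollary 2.4, we may apply the Cauchy–Schwarz inequality to $\iota$ and $\psi\kappa_n$. It gives $\gamma(\psi)^2\|\kappa_n\|^2\leq\|\iota\|^2\|\psi\|^2$. By Claim 2.3, Proposition 4.1 and (2.1),
$$\frac{c_S^2u^k}{(m!\,k!)^2}\cdot\frac{m!\,k!}{n!}\,h_k(N+2m)\ \leq\ \frac{(k+1)c_S}{m!}\cdot\frac c{n!}.$$
This is (4.4). $\blacksquare$

**Proposition 4.3:** One has
$$c_S\,(2r)^m\,p(\sqrt\rho)^2\ \leq\ (k+1)(n+1)\prod_{j=0}^{m-1}\frac{(n-j)(n+b_2+j)}{b_2+1+2j}.\tag{4.5}$$

**Proof. Step 1: pairing with the Todd class.** Put $\Psi=\sum_{l\geq m}\gamma(\tau_l)G_l$. By (4.2) and Claim 2.3, every unit vector $y$ satisfies
$$\langle\iota f,v(y)\rangle=f(y)\,\Psi\big((\varepsilon,y)\big).\tag{4.6}$$
Take $f=\beta^m$ and $y=(\alpha_x+r\beta)/\sqrt{2r}$. Then $f(y)=(2r)^{-m/2}$ and $(\varepsilon,y)=-q(R,x)/\sqrt\rho$. By (2.2) and (4.1), the left side of (4.6) is $\frac{c_S}{m!}\,p(-q(R,x))$. Since $x$ is arbitrary,
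$$\Psi(t)=\frac{c_S\,(2r)^{m/2}}{m!}\,p(\sqrt\rho\;t).\tag{4.7}$$

**Step 2: the value at $t=1$.** Consider the $\mathfrak{so}(W)$-map
$$\eta:=\sum_{l=m}^n\binom lm\tau_l\kappa_l .$$
Claim 2.3 gives $G_l(1)=\binom lm\|\kappa_l\|^2$. Therefore $[\iota,\eta]=\Psi(1)$, and
$$\|\eta\|^2=\sum_{l=m}^n\|\tau_l\|^2\binom lm h_{l-m}(N+2m).$$
Iterating the identity $h_{l-1}(N+2)=\frac{N+l-2}{N-1}h_l(N)$, we find
$$\binom lm h_{l-m}(N+2m)=\frac{h_l(N)}{m!}\prod_{j=0}^{m-1}\frac{(l-j)(l+b_2+j)}{b_2+1+2j}.$$
The product is largest for $l=n$. By (2.2),
$$\|\eta\|^2\leq\frac{n+1}{m!}\prod_{j=0}^{m-1}\frac{(n-j)(n+b_2+j)}{b_2+1+2j}.$$
Now (4.5) follows from $\Psi(1)^2\leq\|\iota\|^2\|\eta\|^2$, together with (4.7) and Proposition 4.1. $\blacksquare$

**Example 4.4:** Take a prime exceptional divisor of square $-2$ on a manifold of $K3^{[2]}$ type. Then $k=m=1$, $u=2$, $c_S=1$ and $\rho=5$. Both sides of (4.4) equal $2$, and both sides of (4.5) equal $25/2$.

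### 4.2. A lower bound from Lagrangian tori

**Theorem 4.5:** Let $\ell\in H^2(M,\mathbb Z)$ be primitive and isotropic. Then some projective deformation of $M$ has a Lagrangian fibration $\pi$ over $\mathbb P^n$ with $c_1(\pi^*\mathcal O(1))=\pm\ell$.

**Proof:** On a deformation whose Picard group is generated by $\ell$, the Kähler cone is the positive cone, so $\pm\ell$ is nef. By the SYZ conjecture, proved in [EM, Theorem 1.2] and [OA1], a multiple of $\ell$ defines a Lagrangian fibration. The fibration persists under small deformations keeping $\ell$ of type $(1,1)$ [Mat], so we may assume that its total space is projective. The base is then $\mathbb P^n$ by [OA2, Theorem 1.1]. Finally, $\pi^*\mathcal O(1)$ is primitive by [KV]. $\blacksquare$

**Theorem 4.6:** (Shen–Yin, Voisin; [SY, Theorem 0.4]) Let $T$ be a smooth fibre of a Lagrangian fibration on a projective simple hyperkähler manifold. The image of the restriction of rational cohomology to $T$ is spanned by the powers of an ample class. $\blacksquare$

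Let $d>0$ be the greatest common divisor of the integers $q(R,\ell)$, taken over all isotropic $\ell\in H^2(M,\mathbb Z)$.

**Proposition 4.7:** The number $c_S^{\,n}\,d^{\,kn}/c^{\,m}$ is a positive integer. In particular,
$$c_S^{\,n}\,d^{\,kn}\geq c^{\,m}.\tag{4.8}$$

**Proof. Step 1: restricting $[Z]$ to a torus.** Let $\ell=c_1(\pi^*\mathcal O(1))$ be as in Theorem 4.5, and let $T$ be a smooth fibre, so that $[T]=\ell^n$. Let $x$ be a rational ample class with $q(x,\ell)=1$, and put $\vartheta=x|_T$. The Fujiki relation gives $\int_T\vartheta^n/n!=c$.

The subvariety $Z$ need not exist in this complex structure, but $[Z]$ is still an integral cohomology class. By Theorem 4.6, $[Z]|_T=\mu\,\vartheta^k/k!$ for some $\mu\in\mathbb Q$. Evaluate (4.3) at $s\ell+tx$ and take the coefficient of $s^nt^m$. We get
$$\binom nk\,\mu\,c=\int_M[Z]\,\ell^n\,\frac{x^m}{m!}=\binom nk\,c_S\,q(R,\ell)^k .$$
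So $\mu=c_S\,q(R,\ell)^k/c$.

**Step 2: integrality.** In a suitable basis of $H^1(T,\mathbb Z)$, one has $\vartheta=\sum a_i\,e_i\wedge f_i$ with $a_i\in\mathbb Q^{>0}$ and $a_{i+1}/a_i\in\mathbb Z$. Here $a_1\cdots a_n=c$. Since $[Z]|_T$ is integral, $\mu\,a_1\cdots a_k\in\mathbb Z$. Also,
$$\frac{c^k}{(a_1\cdots a_k)^n}=\prod_{i\leq k<i'}\frac{a_{i'}}{a_i}\in\mathbb Z .$$
It follows that $\mu^nc^k=c_S^{\,n}\,q(R,\ell)^{kn}/c^{\,m}$ is an integer.

This holds for every primitive isotropic $\ell$. The number $d^{kn}$ is an integral linear combination of the numbers $q(R,\ell)^{kn}$, which proves the proposition. $\blacksquare$

## 5. MBM classes and the Kähler cone

It remains to eliminate $c_S$ and $c$ from (4.4), (4.5) and (4.8).

### 5.1. Two numerical inequalities

Put
$$U=\frac34(k+2),\qquad\rho_0=\frac{(n+3)^2}4,\qquad K=(k+1)(n+1)\,U^m\prod_{j=0}^{m-1}\frac{(n-j)(n+5+j)}{6+2j}.$$

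**Claim 5.1:** One has $(k+1)!\leq U^k\,h_k(N+2m)$.

**Proof:** The function $h_k$ is non-decreasing, and $h_k(6)=\frac{(k+2)(k+3)}{6\cdot2^k}$. So it suffices to show that
$$f(k):=\frac{6\,(k+1)!}{(k+2)(k+3)}\left(\frac8{3(k+2)}\right)^k\leq1 .$$
We have $f(0)=1$. With $x=k+2$,
$$\frac{f(k)}{f(k+1)}=\frac38\left(1+\frac1x\right)^x\left(1+\frac1{x+1}\right)\geq\frac38\left(1+\frac1x\right)^{x+1/2}>\frac{3e}8>1.\qquad\blacksquare$$

**Claim 5.2:** One has $\rho_0^m\,p(\sqrt{\rho_0})^2\geq K$. The inequality is strict if $m>0$.

**Proof:** Put
$$B_j=\binom{k+1+j/2}{k}=\frac1{k!}\prod_{i=1}^k\left(i+1+\frac j2\right).$$
Then $B_0=k+1$ and $B_m=p(\sqrt{\rho_0})$. The sequence $B_j$ is log-concave, so
$$\left(\frac{B_{j+1}}{B_j}\right)^2\geq\frac{B_{j+2}}{B_j}=\frac{2k+4+j}{4+j}.$$
Multiply these inequalities for $0\leq j<m$, and use $\frac{k+1}{n+1}=\prod_{j<m}\frac{n-j}{n+1-j}$. The result is
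$$\frac{\rho_0^mB_m^2}{K}\ \geq\ \prod_{j=0}^{m-1}\left[\frac{(n+3)^2}{(n+1-j)(n+5+j)}\cdot\frac{2k+4+j}{2k+4}\cdot\frac{12+4j}{12+3j}\right].$$
The last two factors are at least $1$. The first is greater than $1$, because $(n+1-j)(n+5+j)=(n+3)^2-(j+2)^2$. $\blacksquare$

### 5.2. The bound and the case of equality

**Proof of Theorem 1.9:** Take $X$ from Proposition 3.1, and $Z$, $P$ from Theorem 3.6. Monodromy preserves the set of normalized classes. So $R=\pm dz$, with $d$ as in Subsection 4.2.

By (4.4) and Claim 5.1,
$$c_S\,(u/U)^k\leq c.\tag{5.1}$$
Eliminating $c_S$ from (5.1) and (4.8) gives $u\leq d\,U\,c^{1/n}$. This is the second bound of the theorem.

Eliminating $c$ instead gives
$$c_S\geq d^{-n}(u/U)^m .$$
Substitute this into (4.5). The right side of (4.5) is non-increasing in $b_2$, so we may replace $b_2$ by $5$. We obtain
$$\rho^m\,p(\sqrt\rho)^2\leq d^{\,n}K.\tag{5.2}$$

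Suppose that $\rho\geq\rho_0$. The roots of $p$ are symmetric about $0$ and have absolute value at most $\frac{k-1}2$. Hence $p(t)/t^k$ is positive and non-decreasing for $t\geq\sqrt{\rho_0}$. By Claim 5.2,
$$\rho^m\,p(\sqrt\rho)^2\ \geq\ (\rho/\rho_0)^n\,\rho_0^m\,p(\sqrt{\rho_0})^2\ \geq\ (\rho/\rho_0)^n\,K.$$
Together with (5.2), this gives $\rho\leq d\rho_0$. The same inequality is trivial if $\rho<\rho_0$. Since $\rho=2ru$, this is the first bound. $\blacksquare$

**Proof of Theorem 1.7:** By Theorem 1.9,
$$-q(z)=\frac u{d^2}\leq\frac1d\cdot\frac{(n+3)^2}{8r},$$
which proves the inequality.

Suppose that $q(z)=-\frac{(n+3)^2}{8r}$. Then $d=1$ and $\rho=\rho_0$. By (5.2) and Claim 5.2, $m=0$. Thus $Z=P$ is a Lagrangian $\mathbb P^n$, its lines have class $\pm z$, and $c_S=1$.

In the proof of Proposition 4.3 we now have $\iota(1)=[P]$ and $\eta(1)=v(\varepsilon)$. Moreover,
$$\|\iota\|^2\leq n+1,\qquad\|\eta\|^2=n+1,\qquad[\iota,\eta]=p(\sqrt{\rho_0})=n+1 .$$
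By Corollary 2.4, $\iota=\eta$. That is, $[P]=v(\varepsilon)$.

For unit vectors $y,y'$, Claim 2.3 shows that $\langle v(y'),v(y)\rangle$ is a fixed polynomial in $(y',y)$. Taking $y'=\varepsilon$ and using (4.6) and (4.7), we see that this polynomial is $p(\sqrt{\rho_0}\,t)$.

Now take $y'=y_0$ and $y=(\alpha_x+r\beta)/\sqrt{2r}$, so that $(y',y)=1+\frac{q(x)}{4r}$. By (2.2),
$$\int_Me^x\operatorname{td}=p\left(\frac{n+3}2\Big(1+\frac{q(x)}{4r}\Big)\right)=\binom{\frac{n+3}{8r}\,q(x)+n+1}{n}.\qquad\blacksquare$$

**Proof of Corollary 1.10:** Let $z$ be a normalized MBM class of type $(1,1)$. By Theorem 1.4, $q(\omega,z)\neq0$, so we may assume that $q(\omega,z)>0$. By Theorem 1.7, the hypothesis applies to $z$, and $q(a,z)>0$. Thus the segment from $\omega$ to $a$ lies in the positive cone and meets no MBM hyperplane. By Theorem 1.4, $a$ is Kähler. $\blacksquare$
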